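# The correlation length of planar sigma models with values in compact Riemannian homogeneous spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be a sphere $\mathbb S^{N-1}$, $N\ge4$, or a compact simple Lie group, and let $\kappa$ be its Einstein constant. We prove that the correlation length of the $M$-valued sigma model on the square lattice is at most $\exp((2\pi/\kappa+o(1))\beta)$, which is the value predicted by Polyakov. For every other homogeneous space of a compact semisimple group we obtain an explicit bound of the same form. The proof rests on the conservation laws generated by the Killing fields of $M$.

## 1. Introduction

Lattice fields with values in a compact homogeneous space describe ferromagnets and serve as two-dimensional analogues of Yang–Mills fields. In the plane their symmetry is never broken, see Mermin and Wagner [MW]. In 1975 Polyakov [Po] predicted that a non-abelian symmetry has a much stronger effect. Correlations should decay exponentially at every inverse temperature $\beta$, on a length $\xi(\beta)$ governed by the curvature of the target. For a sphere or a compact simple Lie group with $\mathrm{Ric}=\kappa g$, $\kappa>0$, the prediction is
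$$\lim_{\beta\to\infty}\frac{\log\xi(\beta)}{\beta}=\frac{2\pi}{\kappa},\tag{1.1}$$
see also Friedan [Fr], Hasenfratz and Niedermayer [HN] and Balog et al. [BNNW]. The purpose of this paper is to prove the inequality $\le$ in (1.1) for all spheres $\mathbb S^{N-1}$ with $N\ge4$ and all compact simple Lie groups. Thus, to exponential order, the mass $1/\xi$ is at least as large as predicted.

We first compare this with what is known.

- Kupiainen [K] proved exponential decay for spheres when $\beta/N$ is fixed and $N$ is large. The later history is described in [AGS].
- Exponential decay for all $N\ge3$ and all $\beta$ was obtained in 2026 by OpenAI [O1] and by Ding, Huang and Yang [DHY].
- For $\mathbb S^3=SU(2)$, OpenAI [O2] proved that the mass is of order $\sqrt\beta e^{-\pi\beta}$.
- For $N\ge4$, Pei [Pe] obtained decay on the scale $e^{(\pi+o(1))\beta}$, whereas (1.1) asks for $2\pi/(N-2)$ in place of $\pi$.
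- Oshikawa [Os] proved faster than polynomial decay for $\mathbb{RP}^2$.

To the best of our knowledge, our inequality is new for every sphere with $N\ge5$ and every simple group of rank at least two. We do not prove the inequality $\ge$ in (1.1). The classical infrared bound gives it up to a constant factor, which for spheres is $(N-2)/N$.

We now describe the model. Let a compact semisimple group $G$ act orthogonally on $\mathbb R^N$ and let $M$ be an orbit. By the Moore–Schlafly theorem [MS], every Riemannian homogeneous space of $G$ arises in this way. On a discrete torus $\mathbb T$ we consider the probability measure
$$\mathbb P(du)\propto\exp\Big(-\frac\beta2\sum_{\{x,y\}}|u_x-u_y|^2\Big)\prod_{x\in\mathbb T}du_x,\tag{1.2}$$
where the sum runs over the edges and $du_x$ is the invariant probability measure on $M$.

Our starting point is the device used by Brzeźniak and Ondreját [BO, Proposition 7.1], after Hélein [He] and Freire [F], to solve stochastic wave equations in homogeneous spaces. When the equation is paired with a Killing field $p\mapsto Xp$, the constraint drops out. What remains is a conservation law for the current $\langle\partial u,Xu\rangle$, and this law survives weak limits. We use the same currents, with conditional expectations in place of weak limits. Their conservation law then holds exactly on every scale. Applied twice, with non-commuting Killing fields, it shows that the stiffness of the system falls by $\kappa/2\pi$ per logarithmic unit of length.

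Several other ingredients have antecedents. Conservation laws in equilibrium are known as Ward identities, see [MW, AS]. Monotone coefficients attached to boxes come from homogenization [AKM]. Variational bounds with quadratic test functions appear in [LQSY], and invariant convex sets of tensors in [Ha]. The last step is a cluster representation in the manner of Edwards and Sokal [ES]. The proof uses none of the results of 2026 listed above.

## 2. Notation and conventions

- $G$ is compact, connected and simply connected, with Lie algebra $\mathfrak g$. The orbit $M$ has positive dimension and, after a translation, barycentre $0$.
- The inner product on $\mathfrak g$ is the multiple of the Killing form for which $\max\{|Xp|:|X|=1,\ p\in M\}=1$. We fix an orthonormal basis $(X_\alpha)$ and define $c_{\mathfrak g}>0$ by $\sum_\alpha[[X,X_\alpha],X_\alpha]=-c_{\mathfrak g}X$.
- $\mathbb T=(\mathbb Z/2^j\mathbb Z)^2$, and $|x-y|$ is the maximum distance. Edges are written $e=(x,y)$ with $y=x+e_i$.
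- A *one-form* $A=(A_e)$ is a $\mathfrak g$-valued function on the edges, or equivalently a $\mathfrak g^2$-valued function of $x$. Brackets with one-forms are taken componentwise. For $a:\mathbb T\to\mathfrak g$ we put $da_e=a_y-a_x$ and $\bar a_e=\frac12(a_x+a_y)$.
- A *trigonometric form* of period $P$ and frequency $j\in\mathbb Z^2$ is $\cos(2\pi j\cdot x/P)$ or $\sin(2\pi j\cdot x/P)$ times a basis vector of $\mathfrak g^2$.
- A smooth function on $\mathbb R^2$ *varies on scale $r$* if $|\nabla^jf|\le C_jr^{-j}$ for all $j\ge0$. Such functions are restricted to the lattice without comment.
- Symmetric operators are identified with quadratic forms, and $T(X)=T(X,X)$. The Hilbert–Schmidt norm is $|T|$. A form on $\mathfrak g$ acts on $\mathfrak g^2$ by $T(A)=T(A_1)+T(A_2)$.
- An *$L$-square* is a set $q=z+[0,L)^2$ with $z\in L\mathbb Z^2$. Its edges are the $(x,y)$ with $x\in q$, its closure is $\bar q$ and its boundary is $\partial q$. The *skeleton* $\Sigma_L$ is the union of these boundaries. Sides of squares are always powers of two, at most $e^{\beta^{3/2}}$, and at most a quarter of the side of $\mathbb T$.
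- Constants $C,c>0$ depend only on $G$ and $M$, and $\beta$ is large in terms of them. We put $n=\lceil\log^2\beta\rceil\log2$, and $\Delta$ is the power of two in $[\beta^{100},2\beta^{100})$.

## 3. The Gibbs measure

For a one-form $A$ let
$$H(u,A)=-\beta\sum_e\langle u_x,e^{A_e}u_y\rangle,\qquad J(A)=\beta\sum_e\langle u_y-u_x,A_eu_x\rangle .$$
The density in (1.2) is proportional to $e^{-H(u,0)}$, and the current $J$ is the derivative of $H(u,\cdot)$ at $0$. The following diamagnetic inequality is classical, cf. [BFS, FILS].

**Lemma 3.1.** *For every one-form $A$,*
$$\mathbb E\,e^{H(u,0)-H(u,A)}\le1,\qquad \mathbb E\,e^{J(A)}\le e^{\frac\beta2\sum_e|A_e|^2}.\tag{3.1}$$

*Proof.* For orthogonal matrices $V=(V_e)$ let $\mathcal Z(V)=\int\exp\big(\beta\sum_e\langle u_x,V_eu_y\rangle\big)du$. Among the maximizers of $\mathcal Z$ take one with the fewest edges at which $V_e\ne I$. Suppose there is such an edge. Cut the torus into two equal halves by lines through midpoints of edges, so that this edge is cut.

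The kernel $e^{\beta\langle z,z'\rangle}$ is positive definite, so the Cauchy–Schwarz inequality gives $\mathcal Z(V)^2\le\mathcal Z(V^+)\mathcal Z(V^-)$. Here $V^\pm$ equals $V$ on one half, its mirror image on the other half, and $I$ on the cut. Both are maximizers, and one of them has fewer non-trivial edges than $V$. This contradiction proves the first inequality.

The second follows because $H(u,-A)-H(u,0)\le-J(A)+\frac\beta2\sum|A_e|^2$. ∎

We write $\mathbb E_q$ and $\mathbb P_q$ for conditioning on all spins outside the interior of $\bar q$. Given the spins on $\Sigma_L$, the interiors of the $L$-squares are independent.

**Definition 3.2.** For each $L$-square $q$ let $E_q$ be an event determined by the spins in $\bar q$. The family is *$p$-rare* if $\mathbb P(\bigcap_{q\in S}E_q)\le p^{|S|}$ for every set $S$ of $L$-squares. It is *rare* if this holds with $p=e^{-cn^2}$, and *very rare* if it holds with $p=e^{-n^2}$.

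Our induction hypothesis concerns very rare families, so the constant $c$ will not deteriorate from one scale to the next.

**Lemma 3.3.** *Let $(E_q)$ and $(E'_q)$ be $p$-rare.*

1. *The events $E_q\cup E_q'$ are $2\sqrt p$-rare.*
2. *The events that $E_q$ occurs for at least $j$ of the squares $q$ in an $L'$-square are $((L'/L)^2p)^j$-rare.*
3. *The events $\{\mathbb P_q(E_q)>\sqrt p\}$ are $\sqrt p$-rare.*

*Proof.* The first two claims are union bounds. The third follows from Markov's inequality and $\mathbb E\prod_{q\in S}\mathbb P_q(E_q)=\mathbb P(\bigcap_{q\in S}E_q)$. ∎

## 4. The main result

**Theorem 4.1.** *Consider either of the following cases.*

- **(G)** *$M$ is arbitrary and $\kappa=c_{\mathfrak g}/4$.*
- **(S)** *$M=\mathbb S^{N-1}$ with $N\ge4$, $G=\mathrm{Spin}(N)$ and $\kappa=N-2$.*

*There are $C$ and $\beta_0$ such that for all $\beta\ge\beta_0$, all tori $\mathbb T$ and all $x,y\in\mathbb T$,*
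$$|\mathbb E\langle u_x,u_y\rangle|\le Ce^{-|x-y|/R},\qquad R=\exp\Big(\frac{2\pi}{\kappa}\beta+\frac{C\beta}{\log\beta}\Big).$$

For any weak limit of the measures (1.2) as $\mathbb T$ grows, define
$$\xi(\beta)^{-1}=-\lim_{j\to\infty}j^{-1}\log\mathbb E\langle u_0,u_{je_1}\rangle .$$

**Corollary 4.2.** *In both cases, with $p\in M$,*
$$\frac{2\pi|p|^2}{N}\le\liminf_{\beta\to\infty}\frac{\log\xi(\beta)}\beta\le\limsup_{\beta\to\infty}\frac{\log\xi(\beta)}\beta\le\frac{2\pi}\kappa .$$

*Remark 4.3.* Let $G$ be simple, and let $M$ be its image in a non-trivial irreducible unitary representation, with $G$ acting on the left. This is the principal chiral model. Then $|Xp|=|X|$, and $c_{\mathfrak g}/4$ is the Einstein constant of $M$. So case (G) gives the constant in (1.1). For $SU(k)$ with the interaction $\beta\operatorname{Re}\operatorname{tr}(u_x^*u_y)$ this constant is $4\pi/k$.

*Remark 4.4.* For $\mathbb S^3=SU(2)$ both cases apply, and by [O2] the resulting constant is optimal. For a symmetric space of a simple group, such as $\mathbb S^2$ or $\mathbb{CP}^k$, the Einstein constant is $c_{\mathfrak g}/2$. There case (G) gives twice the predicted exponent.

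*Remark 4.5.* We make no claim about correlations of $G$-invariant observables or about uniqueness of the Gibbs state.

## 5. A coarse-grained conservation law

Let $H_q$ be the part of $H$ carried by the edges of an $L$-square $q$. Integrating over the interior spins, we define a function of $u|_{\partial q}$ and $A$ by
$$F_q(u,A)=-\log\int e^{-H_q(u,A)}\,du_{\mathrm{int}} .$$
Let $J_q$, $K_q$ and $F_q'''$ be its first three derivatives in $A$ at $A=0$. The *stiffness* $k_q$ is the restriction of $L^{-2}K_q$ to the constant forms $A\in\mathfrak g^2$. We have
$$K_q(A)=\beta\,\mathbb E_q\sum_{e\in q}\langle A_eu_x,A_eu_y\rangle-\operatorname{Var}_qJ(1_qA)\le\beta\sum_{e\in q}|A_e|^2.\tag{5.1}$$

Given a larger square $Q$, let $W_Q$, $\bar J$ and $\bar K$ be the sums of $F_q$, $J_q$ and $K_q$ over $q\subset Q$. Under $\mathbb P_Q$, the spins of $\Sigma_L$ inside $Q$ have density proportional to $e^{-W_Q(u,0)}$. Integrating them out gives
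$$K_Q(A)=\mathbb E_Q\bar K(A)-\operatorname{Var}_Q\bar J(A).\tag{5.2}$$

For $a:\mathbb T\to\mathfrak g$ put $D_af(u)=\frac d{ds}f(e^{sa}u)|_{s=0}$ and $S(a)=\bar J(da)$.

**Lemma 5.1.** *For every $a$ and every one-form $B$,*
$$D_aJ_q(B)=K_q(da,B)+J_q([B,\bar a]),\tag{5.3}$$
$$D_aK_q(B)=2K_q(B,[B,\bar a])+F_q'''(B,B,da)+\tfrac16J_q([B,[B,da]]).\tag{5.4}$$
*If $a$ is supported in the interior of $Q$ and $f$ is a Lipschitz function of the spins on $\Sigma_L$, then*
$$\mathbb E_Q[S(a)f]=\mathbb E_Q[D_af].\tag{5.5}$$

*Proof.* The measure on $M$ is invariant, so
$$F_q(gu,A)=F_q(u,A^g),\qquad e^{A^g_e}=g_x^{-1}e^{A_e}g_y.\tag{5.6}$$
For $g=e^{sa}$, the Baker–Campbell–Hausdorff formula gives
$$\partial_sA^g|_{s=0}=da+[A,\bar a]+\tfrac1{12}[A,[A,da]]+O(|A|^3).$$
Differentiate (5.6) in $s$ and compare terms of order $0$, $1$ and $2$ in $A$. This gives $D_aW_Q(u,0)=S(a)$, (5.3) and (5.4). Killing fields are divergence free, so integration by parts gives (5.5). ∎

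If $a=\psi X$ with $\psi$ scalar and $X$ fixed, then $[da,\bar a]=0$. Hence (5.3) and (5.5) imply
$$\mathbb E_Q\bar K(da)=\mathbb E_QS(a)^2\ge0 .\tag{5.7}$$

We also need bounds on $F_q$ that do not depend on $L$. Let $\|A\|_q$ be the infimum of $\max_{j\le3}L^{1+j}\|\nabla^j\tilde A\|_\infty$ over all functions $\tilde A$ on $\mathbb R^2$ that agree with $A$ at the sites of $q$. Put
$$Z_q=\sup\{J(1_qA):\|A\|_q\le1\}.$$
We call $q$ *regular* if $\mathbb E_qe^{Z_q/\beta}\le e^{\beta^2}$.

**Lemma 5.2.** *Irregular squares are $Ce^{-\beta^2}$-rare. If $q$ is regular and $\|A\|_q\le\frac12\beta^{-4}$, then for $j=1,2,3$ the $j$-th derivative of $F_q$ at $A$ has norm at most $C\beta^{4j}$ with respect to $\|\cdot\|_q$.*

*Proof.* Cut $\tilde A$ off and expand it in trigonometric forms $f$ of period $4L$. This gives
$$Z_q\le C\sum_f\pi_f|J(1_qf)|/L,$$
where $\pi_f$ is a probability vector proportional to $(1+|j|)^{-3}$ and $j$ is the frequency of $f$. By Jensen's inequality, the bound $e^{|z|}\le e^z+e^{-z}$ and (3.1),
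$$\mathbb E\prod_{q\in S}\mathbb E_qe^{Z_q/\beta}=\mathbb E\exp\Big(\beta^{-1}\sum_{q\in S}Z_q\Big)\le C^{|S|}.$$
The first claim follows by Markov's inequality.

Now let $q$ be regular, and let $A$ be complex with $\|A\|_q\le\beta^{-4}$. Then $|H_q(u,A)-H_q(u,0)|\le2\beta^{-4}Z_q+C\beta^{-7}$. By Jensen's inequality,
$$|\mathbb E_qe^{H_q(u,0)-H_q(u,A)}-1|\le e^{3/\beta}-1 .$$
Thus $F_q(u,A)-F_q(u,0)$ is holomorphic and bounded by $1$ on this ball, and Cauchy's estimates apply. ∎

In particular, if $q$ is regular and $B,B'$ vary on a scale $r\ge L$, then $|k_q|\le C\beta^8$ and
$$K_q(B,B')=\int_qk_q(B(x),B'(x))\,dx+O(\beta^8L^3/r).\tag{5.8}$$

## 6. The target manifold $M$

The geometry of $M$ enters through one algebraic inequality. For a quadratic form $h$ on $\mathfrak g$ or $\mathfrak g^2$ let $h^\sharp(A)=\sum_\alpha h([A,X_\alpha])$. For a form $T$ on $\mathfrak g$ and $t\ge0$ define
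$$\mathcal Q_T(X)=\sum_{\alpha,\gamma}T(X_\alpha,X_\gamma)\,T([X,X_\alpha],[X,X_\gamma]),\qquad \mathcal R_t(T)=t(2T^\sharp-c_{\mathfrak g}T)-t^2\mathcal Q_T .$$
Then $\mathcal R_t(T)=\mathcal R_1(tT)$, and $\mathcal Q_T\ge0$ whenever $T\ge0$. Moreover,
$$\mathcal R_t(\rho I)=c_{\mathfrak g}(t\rho-t^2\rho^2)I.\tag{6.1}$$

We introduce an Ad-invariant space $\mathcal V$ of forms on $\mathfrak g$, an invariant linear functional $\ell$ on it, and a number $\theta$.

- In case (G), $\mathcal V=\mathbb RI$, $\ell(\rho I)=\rho$ and $\theta=\frac12$.
- In case (S), $|X|^2=\frac12\operatorname{tr}X^{\mathsf T}X$ and $c_{\mathfrak g}=2(N-2)$. The space $\mathcal V$ consists of the forms $T_m(X)=\operatorname{tr}(XmX^{\mathsf T})$ with $m$ a symmetric $N\times N$ matrix. We put $\ell(T_m)=\operatorname{tr}m$ and $\theta=1$.

In both cases $I\in\mathcal V$.

**Lemma 6.1.** *Let $T\in\mathcal V$ and $T\ge0$. Then $T\le\ell(T)I$. If $\ell(T)=1$, there is $P\in\mathcal V$ such that*
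$$\mathcal R_\theta(T)\ge P,\qquad\ell(P)=\kappa,\qquad|P|\le C .$$

*Proof.* Case (G) follows from (6.1).

In case (S) we may assume that $m$ is diagonal. The matrices $E_{ij}=e_ie_j^{\mathsf T}-e_je_i^{\mathsf T}$, $i<j$, form an orthonormal eigenbasis of $T$, with eigenvalues $t_{ij}=m_i+m_j\ge0$. Since $N-2\ge2$, the sum of the $m_k$ with $k\ne i,j$ is non-negative. Hence $t_{ij}\le\ell(T)$.

Let $\ell(T)=1$ and $s=\sum m_k^2$. The form $\mathcal R_1(T)$ is invariant under conjugation by diagonal sign matrices, so it is diagonal in the same basis. For distinct $i,j,k$ we have $[E_{ij},E_{jk}]=\pm E_{ik}$, and matrices with disjoint indices commute. Therefore
$$\begin{aligned}\mathcal R_1(T)(E_{ij})&=\sum_{k\ne i,j}\big(4m_k-2(m_i+m_k)(m_j+m_k)\big)\\&=4-2s-6t_{ij}-(N-4)t_{ij}^2+N(m_i^2+m_j^2)\\&=d_i+d_j+(N-4)\,t_{ij}(1-t_{ij}),\end{aligned}$$
where $d_i=2-s-(N+2)m_i+Nm_i^2$. The last term is non-negative, and $\sum d_i=N-2$. We take $P=T_{\operatorname{diag}(d)}$. ∎

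## 7. Outline of the proof of the main theorem

Let $\mathcal D$ be a closed set of forms on $\mathfrak g$. A square $q$ is *$\mathcal D$-bad* if there is no $T\in\mathcal D$ with $k_q\le T$. We say that $\mathbf H(L,\mathcal D)$ holds if the $\mathcal D$-bad $L$-squares are very rare. From now on
$$L'=e^n\Delta^2L .$$

The central result shows that the stiffness decreases between the scales $L$ and $L'$.

**Proposition 7.1.** *Let $n^{-7}\le\rho\le2\beta$. Let $\mathcal D\subset\{0\le T\le\rho I\}$ be non-empty, closed, convex and Ad-invariant, and assume $\mathbf H(L,\mathcal D)$. Outside a rare family, each $L'$-square $Q$ has the following property. There is a probability measure on $\mathcal D$, depending on $u|_{\partial Q}$, whose mean $\bar T$ and variance $\sigma^2$ satisfy*
$$k_Q\le\bar T-\frac n{2\pi}\mathcal R_t(\bar T)+C\big(t^2n^2\rho\sigma+t^2n^6(\rho+\rho^{3/2})+\beta^{-1}\big)I\tag{7.1}$$
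*for all $0\le t\le\min(2/\rho,n^{-2})$.*

The right-hand side of (7.1) need not be non-negative, and the exceptional squares are only rare. A small further increase of scale repairs both defects.

**Proposition 7.2.** *Let $\mathcal D'\subset\{|T|\le\beta^2\}$ be non-empty, closed and convex, and let the $\mathcal D'$-bad $L'$-squares be rare. Then $\mathbf H(\Delta L',\mathcal D'')$ holds with $\mathcal D''=(\mathcal D'+\beta^{-1}I)\cap\{T\ge0\}$.*

We iterate these two steps until the stiffness is small. At that point large blocks of spins can be rotated almost freely, which gives exponential decay.

**Proposition 7.3.** *If $\mathbf H(L,\{n^{-6}I\})$ holds, then $|\mathbb E\langle u_x,u_y\rangle|\le Ce^{-|x-y|/L'}$.*

## 8. Preparation for the proof of the main theorem

In this section the assumptions of Proposition 7.1 are in force. The letter $q$ denotes $L$-squares, $Q$ denotes $L'$-squares, and $\Lambda=n^2\sqrt\rho$.

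### 8.1. A splitting of the stiffness

Consider the closed convex set of pairs $(k',T)$, where $k'$ is a form on $\mathfrak g^2$, $T\in\mathcal D$ and $k'\le T$. Let $(k'_q,T_q)$ be its point nearest to $(k_q,0)$ in the norm $(|k'|^2+\beta^{-20}|T|^2)^{1/2}$, and put
$$U_q=T_q-k_q'\ge0 .$$
Then $U_q$ is an Ad-equivariant function of $k_q$ with Lipschitz constant $C\beta^{10}$. If $q$ is not $\mathcal D$-bad, then $k_q'=k_q+O(\beta^{-9})$.

For $h\in\{k',T,U\}$ we write
$$h\{B,B'\}=\sum_{q\subset Q}\int_qh_q(B(x),B'(x))\,dx .$$

### 8.2. Bounds on the currents

**Lemma 8.1.** *There are events $\Omega_Q$, determined by the spins on $\Sigma_L\cap\bar Q$ and with rare complements, on which:*

*(a) every $q\subset Q$ is regular and not $\mathcal D$-bad;*

*(b) $|\bar J(1_DB)|\le C\Lambda$ whenever $D\subset Q$ is an $r$-square, $\Delta L\le r\le L'$, and $rB$ varies on scale $r$.*

*Proof.* Failure of (a) is rare by Lemmas 3.3 and 5.2.

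Let $\mathcal L_Q$ be the set of forms $\pm r^{-1}1_Df$, where $D$ is as in (b) and $f$ is a trigonometric form of period $4r$ and frequency $|j|\le(r/L)^{1/2}$. It has at most $e^{Cn}$ elements. Let $\Omega_Q$ be the event that (a) holds and $\bar J(B)\ge-\Lambda$ for all $B\in\mathcal L_Q$.

Put $s=n/\sqrt\rho$. Suppose that (a) holds and that $\bar J(B)<-\Lambda$ for some $B\in\mathcal L_Q$. The corresponding $f$ varies on scale $(rL)^{1/2}$. So Taylor's formula, Lemma 5.2 and (5.8) give
$$W_Q(u,sB)-W_Q(u,0)\le-s\Lambda+C\rho s^2+1\le-n^3/2 .$$
For any set $S$ of $L'$-squares and any choice of $B_Q\in\mathcal L_Q$, the first inequality in (3.1), applied to $s\sum_{Q\in S}B_Q$, reads
$$\mathbb E\prod_{Q\in S}e^{W_Q(u,0)-W_Q(u,sB_Q)}\le1 .$$
Hence the events under consideration are $e^{Cn-n^3/2}$-rare. By Lemma 3.3 the complements of $\Omega_Q$ are rare.

To prove (b), cut $B$ off and expand it in trigonometric forms of period $4r$. The coefficients are $O(r^{-1}(1+|j|)^{-9})$. The frequencies $|j|\le(r/L)^{1/2}$ therefore contribute at most $C\Lambda$. By Lemma 5.2 the others contribute at most
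$$C\beta^4\,\frac rL\sum_{|j|>(r/L)^{1/2}}|j|^{-6}\le C\beta^4/\Delta\le\Lambda .\qquad∎$$

**Lemma 8.2.** *Let $\Delta L\le r\le e^n\Delta L$. Let $a,b$ be $\mathfrak g$-valued functions and $B,B'$ one-forms such that $a$, $b$, $rB$ and $rB'$ vary on scale $r$. Let $a$ be supported in a disc of radius $2r$ whose centre is at distance at least $4r$ from the complement of $Q$. Then on $\Omega_Q$, up to errors $O(\beta^{-9})$,*
$$D_a\bar J(B)=k'\{\nabla a,B\}+\bar J([B,\bar a]),\tag{8.1}$$
$$D_aD_b\bar J(B)=k'\{[\nabla b,a],B\}+k'\{\nabla b,[B,a]\}+k'\{\nabla a,[B,b]\}+\bar J([[B,\bar b],\bar a]),\tag{8.2}$$
$$D_aU\{B,B'\}=U\{[B,a],B'\}+U\{B,[B',a]\}\quad\text{a.e.}\tag{8.3}$$
*Moreover, $S(a)$ and the last terms in (8.1) and (8.2) are $O(\Lambda)$.*

*Proof.* Only the $O((r/L)^2)$ squares whose closure meets the support of $a$ contribute. On each of them the forms $da$, $db$ and $B$ have norm $O(L/r)$. By Lemma 5.2, the last two terms of the polarized form of (5.4) sum to $O(\beta^{12}L/r)$. So (8.1) and (8.2) follow from (5.3), (5.4) and (5.8).

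Let $X$ be the value of $a$ at a point of $q$, regarded as a constant function. By (5.4) and Lemma 5.2, $D_ak_q=D_Xk_q+O(\beta^{12}L/r)$. The Lipschitz bound then gives $D_aU_q=D_XU_q+O(\beta^{22}L/r)$. By equivariance, $D_XU_q(A)=2U_q(A,[A,X])$. This proves (8.3).

The last claim follows from Lemma 8.1(b), since boundedly many squares of side comparable to $r$ cover the supports involved. ∎

## 9. Decay of the stiffness

*Proof of Proposition 7.1.*

**Step 1. The exceptional squares.** By Lemmas 3.3, 5.2 and 8.1, outside a rare family of squares we have
$$\mathbb P_Q(\Omega_Q^c)\le e^{-cn^2},\qquad\mathbb P_Q(\text{some }q\subset Q\text{ is irregular})\le e^{-c\beta^2}.$$
Fix $Q$ and such boundary spins. The forms $k_q$, $U_q$ and all quantities in Lemma 8.2 are bounded by $e^{Cn}$ when all $q\subset Q$ are regular. In general they are bounded by a power of $\beta L'$, hence by $e^{C\beta^{3/2}}$. Thus $\Omega_Q^c$ contributes at most $e^{-cn^2}$ to the expectation of any product of boundedly many of them. This is smaller than every error term below, so we may use Lemma 8.2 under $\mathbb E_Q$.

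The measure in the proposition is the law of $T_q$ under $\mathbb P_Q$, with $q\subset Q$ chosen uniformly at random. Let $\bar U$ be the corresponding mean of $U_q$, and put $\bar k=\bar T-\bar U$. We abbreviate $\mathsf E=(L')^{-2}\mathbb E_Q$.

Put $r_1=\Delta L$ and $r_2=e^nr_1=L'/\Delta$. Let $Q^\circ$ be the set of points of $Q$ at distance at least $4r_2$ from $\partial Q$. For $y\in Q^\circ$ and $r\in[r_1,r_2]$ we claim that
$$\mathbb E_Q\int_{|x-y|\le r}|U|\,dx\le C\rho r^2.\tag{9.1}$$
Take $a=\psi X_\alpha$ as in Lemma 8.2, with $\nabla\psi=e_i/r$ on this disc. By (5.7) and (5.8), $\mathbb E_QU\{\nabla a,\nabla a\}\le C\rho$. Sum over $i$ and $\alpha$ and use $U\ge0$. This proves (9.1).

**Step 2. The test function.** Fix $A\in\mathfrak g^2$ with $|A|=1$. Let $\psi$ be a smooth radial function supported in the unit disc, normalized by $\int_0^\infty s^3\hat\psi(s)^2ds=1$. Consider the pairs
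$$a(x)=\psi\Big(\frac{x-y}r\Big)X_\alpha,\qquad b(x)=(\partial_i\psi)\Big(\frac{x-y}r\Big)[X_\alpha,A_i],$$
with $r\in[r_1,r_2]$ and $y\in Q^\circ$. Give them the measure $r^{-2}dr\,dy$, summed over $i$ and $\alpha$. Let $\nu$ be the average of this measure and its image under $(a,b)\mapsto(b,a)$.

The tensor $\sum_\alpha X_\alpha\otimes[X_\alpha,A_i]$ is antisymmetric. Hence, for every edge $e$,
$$\int\bar a_e\otimes\bar b_e\,d\nu=0.\tag{9.2}$$

Call $x\in Q$ a *bulk point* if its distance from $\partial Q$ is at least $5r_2$. The other points occupy a fraction $O(1/\Delta)$ of $Q$. For a bulk point $x$ and every $x'$, integration in $y$ gives
$$\Gamma(x,x'):=\int a(x)\otimes b(x')\,d\nu=\int_{\mathbb R^2}e^{\mathrm i\eta\cdot(x'-x)}\,\frac{\mathrm i\,w(|\eta|)}{|\eta|^4}\sum_\alpha X_\alpha\otimes[X_\alpha,\eta\cdot A]\,\frac{d\eta}{4\pi^2}.\tag{9.3}$$
Here $w(s)=\int_{r_1s}^{r_2s}z^3\hat\psi(z)^2dz$. It satisfies $0\le w\le1$ and $\int_0^\infty w(s)\,ds/s=n$. Differentiating in $x'$, we obtain at bulk points
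$$\int a\otimes\nabla b\,d\nu=\frac n{4\pi}\sum_\alpha X_\alpha\otimes[A,X_\alpha],\qquad\int[\nabla b,a]\,d\nu=-\frac{n\,c_{\mathfrak g}}{4\pi}A.\tag{9.4}$$
At the other points both integrals are $O(n)$.

Now define
$$Y_{a,b}=S(a)S(b)-D_bS(a),\qquad Y=\int Y_{a,b}\,d\nu,\qquad v=\int S(a)\,b\,d\nu .$$
Two applications of the conservation law (5.5) give
$$\mathbb E_Q[Y_{a,b}f]=\mathbb E_Q[S(a)D_bf]=\mathbb E_Q[D_aD_bf].\tag{9.5}$$
In particular $\mathbb E_QY=0$. Hence $\operatorname{Var}_Q\bar J(A)\ge2t\,\mathbb E_Q[\bar J(A)Y]-t^2\,\mathbb E_QY^2$. We insert this in (5.2) and add a non-negative term:
$$k_Q(A)\le\bar k(A)-2t\,\mathsf E[\bar J(A)Y]+t^2\,\mathsf EY^2+\mathsf E\,U\{A-2t\nabla v,A-2t\nabla v\}+\beta^{-1}.\tag{9.6}$$
The added term will allow us to replace the unknown form $k'$ by its upper bound $T$.

**Step 3. The terms linear in $t$.** Apply (9.5) and (8.2) with $B=A/r$, and note that $\int r\,d\nu\le Cn(L')^2$. The last term in (8.2) integrates to zero by (9.2). By (9.4) and the symmetry of $\nu$,
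$$\mathsf E[\bar J(A)Y]=\frac n{4\pi}\big(2\bar k^\sharp(A)-c_{\mathfrak g}\bar k(A)\big)+O(\beta^{-1}).\tag{9.7}$$
In the same way, (5.5), (8.3) and (9.4) give
$$\mathsf E\,U\{A,\nabla v\}=\frac n{4\pi}\big(\bar U^\sharp(A)-c_{\mathfrak g}\bar U(A)\big)+O(\beta^{-1}).\tag{9.8}$$

**Step 4. The terms quadratic in $t$.** Put
$$\langle\!\langle h,h'\rangle\!\rangle=\iint h\{\nabla a,\nabla a'\}\,h'\{\nabla b,\nabla b'\}\,d\nu(a,b)\,d\nu(a',b').$$
This bilinear form is symmetric. Moreover $\langle\!\langle U,U\rangle\!\rangle\ge0$, because a product of positive semidefinite kernels is positive semidefinite.

Consider two pairs with parameters $(r,y)$ and $(r',y')$, labelled so that $\delta=r/r'\le1$. We always integrate by parts with the pair of smaller scale. By (9.5) and (5.5),
$$\mathbb E_Q[Y_{a,b}Y_{a',b'}]=\mathbb E_Q\big[D_aD_b(S(a')S(b'))-S(a)D_bD_{b'}S(a')\big],$$
$$\mathbb E_Q[S(a)S(a')U\{\nabla b,\nabla b'\}]=\mathbb E_Q\big[(D_aS(a'))\,U\{\nabla b,\nabla b'\}+S(a')D_aU\{\nabla b,\nabla b'\}\big].$$
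Both vanish unless $|y-y'|\le3r'$.

Let $\Xi=\rho+r^{-2}\int_{|x-y|\le r}|U|\,dx$. Lemma 8.2 applies at scale $r$ to the forms $da'/\delta$, $db'/\delta$ and $\nabla b'/\delta$. It gives
$$D_aS(a')=k'\{\nabla a,\nabla a'\}+O(\delta\Lambda),\qquad|D_aD_bS(a')|+|D_bD_{b'}S(a')|\le C\delta(\Xi+\Lambda),$$
$$|k'\{\nabla a,\nabla a'\}|+|U\{\nabla b,\nabla b'\}|+|D_aU\{\nabla b,\nabla b'\}|\le C\delta\,\Xi .$$
The same bounds hold with $a,b$ or $a',b'$ interchanged, and each factor $S$ is $O(\Lambda)$. Every resulting error is at most linear in $\Xi$, and $\mathbb E_Q\Xi\le C\rho$ by (9.1). So, up to $O(\delta\Lambda(\rho+\Lambda))$, the two expectations above equal
$$\mathbb E_Q\big[k'\{\nabla a,\nabla a'\}k'\{\nabla b,\nabla b'\}+k'\{\nabla a,\nabla b'\}k'\{\nabla b,\nabla a'\}\big]\quad\text{and}\quad\mathbb E_Q\big[k'\{\nabla a,\nabla a'\}U\{\nabla b,\nabla b'\}\big].$$

The $\nu\otimes\nu$-integral of $\delta$ over $\{r\le r',\ |y-y'|\le3r'\}$ is at most $Cn^2(L')^2$. Also $n^2\Lambda(\rho+\Lambda)\le n^6(\rho+\rho^{3/2})$. Since
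$$\langle\!\langle k',k'\rangle\!\rangle+2\langle\!\langle k',U\rangle\!\rangle=\langle\!\langle T,T\rangle\!\rangle-\langle\!\langle U,U\rangle\!\rangle,$$
we conclude that
$$\mathsf EY^2+4\,\mathsf E\,U\{\nabla v,\nabla v\}\le2\,\mathsf E\langle\!\langle T,T\rangle\!\rangle+Cn^6(\rho+\rho^{3/2}).\tag{9.9}$$

Replacing $T$ by $\bar T$ changes the integrand of $\langle\!\langle T,T\rangle\!\rangle$ by at most $C\delta\rho\,r^{-2}\int_{|x-y|\le r}|T-\bar T|\,dx$. It therefore changes $\mathsf E\langle\!\langle T,T\rangle\!\rangle$ by at most $Cn^2\rho\sigma$. With $\Gamma_{ij}=\partial_{x_i}\partial_{x'_j}\Gamma$ we have
$$\langle\!\langle\bar T,\bar T\rangle\!\rangle=\iint\sum_{i,j}(\bar T\otimes\bar T)(\Gamma_{ij}(x,x'))\,dx'\,dx .$$
The inner integral is $O(\rho^2n^2)$ for every $x$. At bulk points, by (9.3) and Plancherel's theorem, it equals
$$\int\frac{w(|\eta|)^2}{|\eta|^4}\,\mathcal Q_{\bar T}(\eta\cdot A)\,\frac{d\eta}{4\pi^2}\le\frac n{4\pi}\mathcal Q_{\bar T}(A).$$
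Consequently
$$\mathsf E\langle\!\langle T,T\rangle\!\rangle\le\frac n{4\pi}\mathcal Q_{\bar T}(A)+Cn^2\rho\sigma+\beta^{-1}.\tag{9.10}$$

**Step 5. Conclusion.** Let $\mathcal E$ denote an error of the size allowed in (7.1). Inserting (9.7)–(9.10) in (9.6) gives
$$k_Q(A)\le\bar T(A)-\frac n{2\pi}\mathcal R_t(\bar T)(A)+\varepsilon\bar U(A)+\mathcal E,\qquad\varepsilon=\frac{t\,n\,c_{\mathfrak g}}{2\pi}.$$
For $t=0$, (5.2) gives the sharper bound $k_Q(A)\le\bar T(A)-\bar U(A)+\beta^{-1}$. Add $\varepsilon$ times this inequality to the previous one and divide by $1+\varepsilon$. The term $\bar U(A)$ disappears. The additional error is at most $\varepsilon n|\mathcal R_t(\bar T)|\le Ct^2n^2\rho$. This proves (7.1). ∎

*Proof of Proposition 7.2.* Call an $L'$-square *defective* if it is irregular or $\mathcal D'$-bad. Such squares are rare. By Lemma 3.3(2), the events that a $\Delta L'$-square $\hat Q$ contains at least $\beta$ of them are $e^{-2n^2}$-rare. By Lemma 3.3(3), outside a very rare family the $\mathbb P_{\hat Q}$-expected proportion of defective squares in $\hat Q$ is at most $1/\Delta$. Fix such a $\hat Q$.

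If $Q\subset\hat Q$ is not defective, let $T_Q$ be the element of least norm in $\mathcal D'$ with $k_Q\le T_Q$. Otherwise let $T_Q$ be a fixed element of $\mathcal D'$. Let $\hat T\in\mathcal D'$ be the $\mathbb P_{\hat Q}$-expectation of the average of the $T_Q$. By (5.2), and by (5.1) on the defective squares, $k_{\hat Q}\le\hat T+\beta^{-1}I$.

It remains to prove that $\hat T+\beta^{-1}I\ge0$. Put $r=\Delta^{1/2}L'$. Let $\chi$ vary on scale $r$, be supported inside $\hat Q$, and equal $1$ at distance at least $r$ from $\partial\hat Q$. Define $\psi_1+\mathrm i\psi_2=r\chi e^{\mathrm ix_1/r}$. Then $\nabla\psi_j$ varies on scale $r$, and $|\nabla\psi_1|^2+|\nabla\psi_2|^2=1$ outside the boundary layer.

Let $|X|=1$. Apply (5.7) in $\hat Q$ to $a=\psi_1X$ and $a=\psi_2X$, and add. Use (5.1) on the defective squares and (5.8) on the others. We obtain
$$0\le\hat T(X)+C\beta^8\Delta^{-1/2}\le\hat T(X)+\beta^{-1}.\qquad∎$$

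## 10. Proof of the main result

*Proof of Proposition 7.3.* Apply Lemma 8.1 with $\rho=n^{-6}$, so that $\Lambda=1/n$. We work with the spins on $\Sigma_L$ and write $W_Q(u)=W_Q(u,0)$.

Suppose that $g:\mathbb R^2\to G$ varies on scale $L'$. Then so does $L'A$, where $A_e=\log(g_x^{-1}g_y)$. By (5.6), Taylor's formula, (5.8) and Lemma 8.1,
$$W_Q(gu)-W_Q(u)=\bar J(A)+\tfrac12\bar K(A)+O(\beta^{12}/\Delta)\le C/n\quad\text{on }\Omega_Q.\tag{10.1}$$

Attach Haar distributed elements $\gamma_z\in G$ to the corners $z$ of the $L'$-squares, independently of each other and of $u$. Let $\Phi_\gamma$ be their interpolation from Lemma A.1, and put $\tau=\Phi_\gamma^{-1}u$. The pair $(\tau,\gamma)$ has density proportional to $\prod_Qe^{-W_Q(\Phi_\gamma\tau)}$.

Let $W_Q^*(\tau)=\sup_{\gamma'}W_Q(\Phi_{\gamma'}\tau)$. Given $(\tau,\gamma)$, declare the squares *open* independently, with probabilities $1-e^{W_Q(u)-W^*_Q(\tau)}$. By (10.1) with $g=\Phi_{\gamma'}\Phi_\gamma^{-1}$, this probability is at most $C/n$ on $\Omega_Q$. Hence, for every set $S$ of squares,
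$$\mathbb P(\text{all }Q\in S\text{ are open})\le\mathbb E\prod_{Q\in S}\big(1_{\Omega_Q^c}+C/n\big)\le(C'/n)^{|S|}.\tag{10.2}$$
Given $\tau$ and the set of open squares, the density of $\gamma$ is proportional to
$$\prod_{Q\text{ open}}\big(e^{-W_Q(\Phi_\gamma\tau)}-e^{-W_Q^*(\tau)}\big).\tag{10.3}$$

By translation invariance we may assume that $x\in\Sigma_L$. Let $Q_x\ni x$ and $Q_y\ni y$ be $L'$-squares. Then $\mathbb E\langle u_x,u_y\rangle=\mathbb E\langle u_x,\tilde u_y\rangle$, where $\tilde u_y$ is the conditional expectation of $u_y$ given the spins on $\Sigma_L$. It depends only on spins in $\bar Q_y$.

Call two squares adjacent if they share a corner. Let $\mathcal C$ be the component of $Q_x$ in the set formed by $Q_x$, $Q_y$ and the open squares. Suppose that $Q_y\notin\mathcal C$, and replace $\gamma_z$ by $h\gamma_z$, $h\in G$, at all corners of squares in $\mathcal C$. Each open square has all or none of its corners changed, so (10.3) is unchanged. The vector $\tilde u_y$ is also unchanged, while $u_x$ becomes $hu_x$. Since $\int_Ghp\,dh=0$ for $p\in M$, the event $Q_y\notin\mathcal C$ contributes nothing to the correlation.

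If $Q_y\in\mathcal C$, there is a self-avoiding path of at least $|x-y|/L'-2$ open squares that starts next to $Q_x$. There are at most $8^j$ such paths of length $j$. By (10.2), this event has probability at most $Ce^{-|x-y|/L'}$. ∎

*Proof of Theorem 4.1.* We construct a deterministic increasing sequence of scales, all at most $R$. If the side of $\mathbb T$ is less than $4R$, the assertion is trivial. So we may assume that these scales satisfy the conventions of Section 2.

For $\rho>0$ define
$$\Psi_\rho(T)=\ell(T)+n^4|T|^2/\rho^2,\qquad\mathcal D_\rho=\{T\in\mathcal V:\ T\ge0,\ \Psi_\rho(T)\le\rho\}.$$
This set is closed, convex and Ad-invariant. By Lemma 6.1 it lies in $\{0\le T\le\rho I\}$. The quadratic term in $\Psi_\rho$ will absorb the term with $\sigma$ in (7.1).

**The initial scale.** Let $L=\Delta$. In case (G), (5.1) gives $k_q\le\beta I$. In case (S), use $2\langle Xu_x,Xu_y\rangle\le|Xu_x|^2+|Xu_y|^2$ in (5.1). This gives
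$$k_q\le T_m+\frac\beta LI,\qquad m=\frac\beta{L^2}\,\mathbb E_q\sum_{x\in q}u_xu_x^{\mathsf T}.$$
In both cases $\mathbf H(\Delta,\mathcal D_{\beta+n^5})$ holds.

**Large stiffness.** Assume $\mathbf H(L,\mathcal D_\rho)$ with $n^{20}\le\rho\le2\beta$. Let $Q$ be a square for which (7.1) holds. Averaging the inequality $\Psi_\rho\le\rho$ gives
$$\Psi_\rho(\bar T)+n^4\sigma^2/\rho^2\le\rho .$$

Suppose first that $\ell(\bar T)\ge\rho/2$, and take $t=\theta/\ell(\bar T)$. By (7.1) and Lemma 6.1, applied to $\bar T/\ell(\bar T)$,
$$k_Q\le T':=\bar T-\frac n{2\pi}P+C\Big(1+\frac{n^2\sigma}\rho\Big)I .$$
Since $|T'-\bar T|\le Cn^2$, the quadratic parts of $\Psi_\rho(T')$ and $\Psi_\rho(\bar T)$ differ by at most $1$. Hence
$$\Psi_\rho(T')\le\rho-\frac{n^4\sigma^2}{\rho^2}-\frac{\kappa n}{2\pi}+C+C\frac{n^2\sigma}\rho\le\rho-\frac{\kappa n}{2\pi}+C_1 .$$
If $\ell(\bar T)<\rho/2$, we take $t=0$, and $T'=\bar T+C\beta^{-1}I$ satisfies the same final bound.

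Apply Proposition 7.2 to the convex set of all $T'\in\mathcal V$ that satisfy this bound and $|T'|\le C\rho$. On this set, changing $\rho$ by $O(n)$ changes $\Psi_\rho$ by at most $1$. We obtain
$$\mathbf H(e^n\Delta^3L,\mathcal D_{\rho'}),\qquad\rho'=\rho-\frac{\kappa n}{2\pi}+C_2 .$$
After at most $\frac{2\pi\beta}{\kappa n}(1+C/n)$ such steps we reach $\rho<n^{20}$. Then $\mathbf H(L,\{n^{20}I\})$ holds.

**Small stiffness.** Assume $\mathbf H(L,\{\rho I\})$ with $n^{-6}\le\rho\le n^{20}$. Now $\sigma=0$, and we take $t=n^{-21}$. By (6.1), the gain in (7.1) is at least $c\rho n^{-20}$, while the error is at most $C\rho n^{-26}$. Proposition 7.2 yields
$$\mathbf H(e^n\Delta^3L,\{\rho'I\}),\qquad\rho'=(1-c'n^{-20})\rho .$$
After at most $n^{21}$ such steps, $\mathbf H(L,\{n^{-6}I\})$ holds.

Each step increases $\log L$ by $n+3\log\Delta=n(1+O(1/\log\beta))$. The final scale therefore satisfies
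$$\log L'\le\frac{2\pi}\kappa\beta+\frac{C\beta}{\log\beta},$$
and Proposition 7.3 completes the proof. ∎

*Proof of Corollary 4.2.* The upper bound follows from Theorem 4.1. The lower bound is classical, and we recall the argument.

Let $\phi(j)=\mathbb E\langle u_0,u_{je_1}\rangle$. By reflection positivity in sites and in edges [FILS], $\phi$ is the moment sequence of a positive measure on $[0,1]$. Hence the limit defining $\xi$ exists, and $\xi^{-1}\le j^{-1}\log(\phi(0)/\phi(j))$ for every $j\ge1$.

By the infrared bound [FSS], $\mathbb E|u_0-u_x|^2$ is at most $N/\beta$ times the effective resistance between $0$ and $x$. This resistance is $\pi^{-1}\log|x|+O(1)$, so
$$\phi(j)\ge|p|^2-\frac N{2\pi\beta}(\log j+C).$$
For small $\varepsilon>0$ take $j=\lfloor\exp((2\pi|p|^2/N-\varepsilon)\beta)\rfloor$. Then $\phi(j)\ge c\varepsilon$ for large $\beta$, and so $\xi\ge j/\log(C/\varepsilon)$. ∎

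## Appendix A. An interpolation lemma

**Lemma A.1.** *To each family $\gamma=(\gamma_z)$ of elements of $G$, indexed by the corners of the $L'$-squares, one can assign a map $\Phi_\gamma:\mathbb T\to G$ that depends measurably on $\gamma$ and has the following properties for every $L'$-square $Q$.*

1. *$\Phi_\gamma|_{\bar Q}$ depends only on the four corner values.*
2. *If these are all multiplied on the left by $h\in G$, so is $\Phi_\gamma|_{\bar Q}$.*
3. *$\Phi_\gamma|_{\bar Q}$ is the restriction of a map that varies on scale $L'$, with constants depending only on $G$.*

*Proof.* Rescale so that $L'=1$. Choose a bounded Borel right inverse $\log:G\to\mathfrak g$ of the exponential map. Choose a smooth function $\chi$ on $[0,1]$ that equals $0$ near $0$ and $1$ near $1$. On the side from $z$ to $z'=z+e_i$ put
$$\Phi_\gamma(z+se_i)=\gamma_z\exp\big(\chi(s)\log(\gamma_z^{-1}\gamma_{z'})\big).$$

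Let $z$ be the lower left corner of $Q$. The loop $\gamma_z^{-1}\Phi_\gamma|_{\partial Q}$ is constant near the corners and is determined by the four logarithms. Such loops form a relatively compact subset of $C^\infty$.

Since $G$ is simply connected, each loop in the closure of this set extends to a smooth map $g_0$ on the plane that is constant outside a compact set. All uniformly close loops have the form $g_0e^f$ with $f:\partial Q\to\mathfrak g$. We extend them by applying a fixed linear extension operator to $f$. A finite cover thus gives a Borel choice of extensions with uniform bounds on all derivatives. Multiplying the chosen extension by $\gamma_z$ defines $\Phi_\gamma$ on $\bar Q$. ∎
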